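# Fast global approximate controllability of Prandtl's boundary layer by the outer pressure alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the two-dimensional unsteady Prandtl equations along a periodic no-slip wall. The only control is the outer flow, that is, the pressure gradient imposed on the layer. We prove that every tangentially analytic state can be steered arbitrarily close to every other one in any positive time. No smallness or monotonicity is assumed. In particular, a suitable outer flow always prevents blow-up. The proof uses steady streaming to deform the layer in arbitrarily short time, and these deformations to make the effective viscosity arbitrarily large. We also show that no nonzero state is exactly null controllable, and that the theorem fails for outer flows which respect a reflection symmetry.

## 1 Introduction

### 1.1 The controlled system and the main result

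Let $T>0$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $t\in(0,T)$, $x\in\mathbb T$ and $y>0$, Prandtl's equations read

$$
\begin{cases}
u_t+uu_x+vu_y-u_{yy}=U_t+UU_x,\\
u_x+v_y=0,\\
u=v=0\ \text{ at } y=0,\qquad u\to U(t,x)\ \text{ as } y\to\infty .
\end{cases}\tag{1}
$$

The control is the outer flow $U$, which imposes the pressure gradient $-P_x=U_t+UU_x$. There is no other force, no suction and no motion of the wall.

Let $E=L^2((0,\infty),(1+y)^4dy)$, with norm $|\cdot|$, and let $\Sigma_\rho=\{x\in\mathbb C/2\pi\mathbb Z:|\operatorname{Im}x|<\rho\}$. We denote by $\mathcal H_\rho$ and $\mathcal A_\rho$ the spaces of bounded holomorphic maps from $\Sigma_\rho$ to $\mathbb C$ and to $E$ which are real for real $x$. Their elements are called *analytic*. A control is an element of $C^\infty([0,T];\mathcal H_\rho)$ for some $\rho>0$.

Solutions are defined in Section 1.5. They are unique and smooth for $t>0$, but need not exist up to time $T$. Our main result is the following.

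**Theorem 1.** *Let $T,\eta,\rho>0$ and $k\in\mathbb N$. Let $U_0,U_1\in\mathcal H_\rho$ and $w_0,w_1\in\mathcal A_\rho$. There is a control $U$ with $U(0)=U_0$ and $U(T)=U_1$ such that the solution of (1) with $u(0)=U_0+w_0$ exists on $[0,T]$, the function $u(T)-U_1$ is analytic, and*

$$\max_{j\le k}\ \sup_{x\in\mathbb T}\big|\partial_x^j\big(u(T)-U_1-w_1\big)\big|\le\eta .$$

When $U_0$ or $U_1$ is zero, our control vanishes near the corresponding time. The theorem can thus be applied successively on the intervals $[n,n+1]$. Consequently, *every analytic initial state gives a global smooth solution for a suitable outer flow*.

The second result shows that Theorem 1 is sharp in two respects.

**Theorem 2.** *Let $u$ be a solution of (1) on $[0,T]$, and let $w=u-U$.*

1. *If $w(T)=0$, then $w(0)=0$.*
2. *Assume that $U$ and $w(0)$ are odd in $x$. If $\int_0^\infty y\,w_x(t,0,y)\,dy<-\frac14$ at $t=0$, then this inequality holds for all $t\in[0,T]$.*

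So one cannot ask for exact controllability, and some symmetric layers can only be brought close to rest by breaking their symmetry.

### 1.2 Lions' problem as a motivation

J.-L. Lions asked whether the Navier–Stokes equations are globally controllable when part of the boundary is an uncontrolled no-slip wall. The difficulty is the boundary layer. Marbach [16] studied a Burgers model of such a layer, with a pressure-like control $u(t)$ and a boundary control, and proved small-time global null controllability. With the pressure-like control alone, even small-time local null controllability fails [17].

The method of [16] led to the solution of Lions' problem for Navier slip conditions [3], and for a no-slip rectangle up to an arbitrarily small phantom force [4]. The no-slip problem was recently solved by Liao, Lü, Wang and Zhang [14] and by Huang, Liu and Zhuo [10]. Both proofs use oscillating layers which are weak enough to be absorbed by the full viscous dissipation.

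These works do not decide whether a boundary layer itself, large and possibly with reverse flow, can be controlled by the pressure. This is the question of [16] with the Burgers model replaced by the true boundary layer equations, and with a pressure allowed to depend on $x$. System (1) has no tangential viscosity, is ill-posed in Sobolev spaces, and develops singularities.

### 1.3 Previous works concerning Prandtl's equations

We begin with positive results. System (1) is locally well-posed for analytic data [22], for tangentially analytic data [15], and in the Gevrey class 2 [5, 13]. Global solutions are known for small analytic data [20], and for monotone data under a favourable pressure [23, 11].

On the negative side, the linearized equations are ill-posed in Sobolev spaces [8], and solutions can blow up in finite time [6, 12].

On the control side, regional null controllability of a linearized Crocco-type model was proved in [18]. We have not found any global controllability result for the nonlinear system in the literature.

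We borrow several ideas:

- The dissipation of a layer with vanishing moments comes from [16, 3, 4].
- Steady streaming is classical [21], and is used for control in [14, 10].
- Composing moves made in arbitrarily short time belongs to the Agrachev–Sarychev method [1, 9]. See [2] for moves given by diffeomorphisms.
- The auxiliary unknowns of Section 2 are those of [5, 13].

### 1.4 Strategy for steering the layer

The motion is made of three kinds of stages.

**Hyperbolic stage.** A very fast oscillation of the outer flow, with small displacement $\delta$, creates a thin sublayer at the wall. We correct the oscillation so that the first moment of the sublayer tends to zero. The correction displaces the fluid by a prescribed amount of order $\delta^2$ (Section 3).

**Passive stage.** The sublayer dissipates in arbitrarily short time, and the rest of the layer has only been transported. By repetition, we realize any analytic deformation along the wall (Section 4).

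**Parabolic stage.** Stretching the layer by a factor $J$ makes it thinner, and multiplies its viscosity by $J^2$. By moving a strongly stretched zone rapidly along the wall, we obtain an arbitrarily large average viscosity. The system then behaves like a heat equation with boundary control (Section 5).

In the usual analytic theory, each oscillation consumes a radius of analyticity of order $\delta$, while we need $\delta^{-2}$ oscillations. Section 2 removes this obstacle by proving that solutions are stable under small perturbations of *any* positive radius.

### 1.5 Lagrangian form and an existence lemma

Let $E^k$ be the space of functions whose derivatives up to order $k$ lie in $E$, and let $E^1_0=\{f\in E^1:f(0)=0\}$. We write

$$|f|_1=|f|+|f_y|,\qquad \mathcal If(y)=\int_0^yf,\qquad m(f)=\int_0^\infty yf\,dy,\qquad D_Rf(y)=R^2f(Ry).$$

Then $\|\mathcal If\|_\infty+|m(f)|\le C|f|$, $\|f\|_\infty\le C|f|_1$ and $m(D_Rf)=m(f)$.

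Let $X(t,x)$ be the flow of $U$, let $J=X_x>0$ and $w=u-U$, and set

$$W(t,x,y)=J\,w(t,X,y/J).\tag2$$

With $\{f,g\}=f_xg_y-f_yg_x$, the function $w$ solves

$$w_t+Uw_x+U_xw-yU_xw_y+\{w,\mathcal Iw\}=w_{yy}.$$

The map $(x,y)\mapsto(X,y/J)$ preserves area, hence the bracket. So (1) becomes

$$W_t-aW_{yy}+N_b(W,W)=0,\qquad W|_{y=0}=\beta,\tag3$$

where

$$a=J^2,\qquad b=J^{-2},\qquad \beta=-JX_t,\qquad N_b(f,g)=\tfrac12(bfg)_x-(b\,\mathcal If)_x\,g_y .$$

From now on the control is $X$, with $X-\mathrm{id}\in C^\infty([0,T];\mathcal H_\rho)$ and $J>0$ for real $x$. We recover $U=X_t\circ X^{-1}$. We allow $X(0)\ne\mathrm{id}$, which amounts to relabelling the particles.

System (3) is invariant under the scaling $(X(t),W(t))\mapsto(X(R^2t),D_RW(R^2t))$. We shall also use two identities, obtained by integration by parts:

$$\partial_t\,m(W)=-J^3X_t-m(N_b(W,W)),\tag4$$

$$m(f^2-f_y\,\mathcal If)=Q(f):=2\int_0^\infty yf^2\,dy+\frac12\Big(\int_0^\infty f\,dy\Big)^2 .\tag5$$

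Strips are always taken so thin that $b$ and $b_x$ are bounded, and that $a$ stays in a compact subset of the sector $|\arg z|<\pi/4$. Let $S(t,s)=\exp\big((\int_s^ta)\,\partial_y^2\big)$ be the Dirichlet heat evolution. It acts separately for each $x$. Its Gaussian kernel gives, on bounded time intervals,

$$|Sf|+\sqrt{t-s}\,|\partial_ySf|\le C|f|,\qquad |Sf|_1\le C|f|_1\quad\text{if }f\in E^1_0.$$

Set $\mathcal KF(t)=\int_0^tS(t,s)F(s)\,ds$, and fix a smooth compactly supported $\chi(y)$ with $\chi(0)=1$. With initial datum $W_0$, system (3) reads

$$W=W^{\rm lin}-\mathcal KN_b(W,W),\qquad W^{\rm lin}=\beta\chi+S(t,0)\big(W_0-\beta(0)\chi\big)+\mathcal K(a\beta\chi''-\beta_t\chi).\tag6$$

A *solution* is a function satisfying (6) such that, for some $\rho>0$, $W\in C([0,T];\mathcal A_\rho)$, $W_y\in C((0,T];\mathcal A_\rho)$, and $\sqrt t\,W_y$ is bounded in $\mathcal A_\rho$. By Cauchy's formula, $x$-derivatives satisfy the same bounds on smaller strips. One-dimensional parabolic regularity then shows that, away from $t=0$, a solution is smooth and is bounded in $L^\infty_tE^1\cap L^2_tE^2\cap H^1_tE$, uniformly on a smaller strip.

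We need a weighted version of the Cauchy–Kovalevskaya estimate of [15]. Let $\theta>0$ be nonincreasing on $(0,T]$, with $\theta(t/2)\le4\theta(t)$ and $\Theta=\int_0^T\theta<\infty$. For $0<\sigma<\min(1,\rho)$, set

$$d(t,x)=\min\Big(1,\ \frac{\rho-|\operatorname{Im}x|}{\sigma}-\frac1\Theta\int_0^t\theta\Big),\qquad [\![f]\!]=\sup_{d>0}\big(|f|+\sqrt t\,|f_y|+d^{1/4}|f_x|\big).$$

The set $\{d>0\}$ contains $[0,T]\times\Sigma_{\rho-\sigma}$. All functions are holomorphic in $x$, and $a$ may be only piecewise continuous in $t$.

**Lemma 1.** *If $|F|\le\theta\,d^{-1/4}$ on $\{d>0\}$, then $[\![\mathcal KF]\!]\le C\Theta/\sigma$. The constant depends only on the range of $a$ and on an upper bound for $T$.*

*Proof.* For $s<t$ we have $2d(s,x)\ge d(t,x)+\Theta^{-1}\int_s^t\theta$. Hence

$$\int_0^t\theta\,d^{-1/4}ds\le C\Theta,\qquad \int_0^t\theta\,d^{-5/4}ds\le C\Theta\,d(t,x)^{-1/4}.$$

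The first bound controls $|\mathcal KF|$. The second controls $|\partial_x\mathcal KF|$, after Cauchy's estimate for $S(t,s)F(s)$ on the disc of radius $\sigma d(s,x)/2$.

In $\partial_y\mathcal KF$, the times $s<t/2$ contribute at most $C\Theta t^{-1/2}$. For $s>t/2$, we use $\theta(s)\le4\theta(t)$ and $2d(s,x)\ge\theta(t)(t-s)/\Theta$. These times contribute at most $C\theta(t)^{3/4}\Theta^{1/4}t^{1/4}$. This is bounded by $C\Theta t^{-1/2}$, because $t\theta(t)\le\Theta$. ∎

From the definition of $N_b$,

$$|N_b(f,g)|\le C\sup(|b|+|b_x|)\;t^{-1/2}d^{-1/4}\,[\![f]\!]\,[\![g]\!].\tag7$$

Take $\theta=t^{-1/2}$. Lemma 1 shows that (6) is solved by contraction whenever

$$\sigma^{-1}\sqrt T\,\sup(|b|+|b_x|)\,[\![W^{\rm lin}]\!]$$

is small. The norm $[\![W^{\rm lin}]\!]$ is finite when the data are analytic on a slightly larger strip. This gives local existence and uniqueness. The fixed point is holomorphic in any complex parameter on which the data and the control depend holomorphically. By Cauchy's estimate, it is therefore locally Lipschitz in $W_0\in\mathcal A_\rho$ and in $X-\mathrm{id}\in C^2([0,T];\mathcal H_\rho)$, after a reduction of the strip.

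**Lemma 2.** *Let $X_0$ be an analytic diffeomorphism, and let $W_0^\tau\to W_0$ in $\mathcal A_\rho$ as $\tau\to0$. Let $X^\tau$ be controls on $[0,\tau]$ such that $X^\tau-X_0$, $\tau X^\tau_t$ and $\tau^2X^\tau_{tt}$ are $O(\tau)$ in $\mathcal H_\rho$. For small $\tau$, the solution starting from $W_0^\tau$ exists on $[0,\tau]$, and $W^\tau(\tau)\to W_0$ in some $\mathcal A_{\rho'}$.*

*Proof.* The function $W^{\rm lin}$ does not depend on $\chi$, so we may use $\chi(y/\sqrt\tau)$ in (6). This gives $[\![W^{\rm lin}-S(t,0)W_0^\tau]\!]=O(\tau^{1/4})$. The nonlinear term is $O(\tau^{1/2})$ by Lemma 1. ∎

## 2 Analysis of the linearized system

### 2.1 Stability with an arbitrarily small radius

Solutions may lose their radius of analyticity at a rate proportional to the size of the flow, as far as Lemma 1 can tell. We now show that a small perturbation loses it only at a rate proportional to the radius itself.

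**Proposition 3.** *Let $\bar W$ be a solution on $[0,T]$ with control $\bar X$. For every sufficiently small $\rho>0$ there is $\rho'>0$ with the following property. If $W_0\to\bar W(0)$ in $\mathcal A_\rho$ and $X-\bar X\to0$ in $C^2([0,T];\mathcal H_\rho)$, then the corresponding solution eventually exists on $[0,T]$, and $W\to\bar W$ in $C([0,T];\mathcal A_{\rho'})$.*

*Proof.* **Reduction.** Lemma 1 gives the result on a short interval $[0,t_0]$, with convergence of $W(t_0)$ in $E^1$, uniformly on a smaller strip. We take $t_0$ as the new origin of time. We reduce $\rho$ so that the data converge on $\Sigma_{2\rho}$, and $\bar W$ is bounded there in $L^\infty_tE^1\cap L^2_tE^2\cap H^1_tE$.

Since $\bar b\bar W$ is real for real $x$, we have $|\operatorname{Im}(\bar b\bar W)|\le C_0|\operatorname{Im}x|$ on $\Sigma_\rho$. For $\mu\in[\frac12,1]$, let

$$s(t)=\mu\rho\,e^{-(C_0+2)t},\qquad\Omega_\mu=\{(t,x):0\le t\le T,\ |\operatorname{Im}x|<s(t)\}.$$

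With $t$ restricted by $(t,x)\in\Omega_\mu$, define

$$\|F\|_\mu^2=\sup_x\int|F|^2dt,\qquad (\|r\|^*_\mu)^2=\sup_x\Big(\sup_t|r|_1^2+\int\big(|r_t|^2+|r_{yy}|^2\big)dt\Big).$$

By Cauchy's formula and the mean value inequality, we may differentiate in $x$ and move $\sup_x$ inside the time integrals. The price is to pass from $\Omega_\mu$ to $\Omega_{\mu'}$, with $\mu'<\mu$, and to lose a power of $\mu-\mu'$. We say that $f$ is *small on* $\Omega_\mu$ if $f$ and $f_x$ are small for the norm $\|\cdot\|_\mu^*$ with $\sup_x$ moved inside the integral.

**The linearized equation.** Let $X$ be close to $\bar X$, and let $\widehat W-\bar W$ be small on $\Omega_\mu$. We claim that the problem

$$r_t-ar_{yy}+N_b(\widehat W,r)+N_b(r,\widehat W)=F,\qquad r|_{y=0}=0,\qquad r|_{t=0}=0\tag8$$

has a solution such that, for fixed constants $C$ and $N$,

$$\|r\|^*_{\mu'}\le C(\mu-\mu')^{-N}\|F\|_\mu .\tag9$$

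Set $A=b\widehat W$, $B=-(b\,\mathcal I\widehat W)_x$ and $L=\partial_t+A\partial_x+B\partial_y-a\partial_y^2$. Then $B_y=-A_x$, and (8) reads

$$Lr+A_xr-(b\,\mathcal Ir)_x\widehat W_y=F.$$

Following [5, 13], we look for $r=\zeta+\widehat W_y\Phi$, where $\Phi=\mathcal IH$ solves $L\Phi=(b\,\mathcal Ir)_x$. Differentiating this last equation in $y$, and computing $L\zeta$ with the product rule, we obtain

$$
\begin{aligned}
LH-A_xH&=(b\zeta)_x+A_{xy}\Phi, & H_y|_{y=0}&=0,\\
L\zeta+A_x\zeta&=F-\big(G_y+2A_x\widehat W_y-A_y\widehat W_x\big)\Phi+2a\widehat W_{yy}H, & \zeta|_{y=0}&=0,
\end{aligned}\tag{10}
$$

where $G=L\widehat W$ and the initial data are zero. Conversely, a solution of (10) gives a solution of (8). The point is that the right-hand side of the second equation contains no $x$-derivative of the unknowns.

Let $\|f\|^2$ be the area integral of $|f|^2$ over $\Sigma_{s(t)}$, with scalar product $\langle\cdot,\cdot\rangle$. Let $\|f\|_\partial^2$ be the integral of $|f|^2$ over $\partial\Sigma_{s(t)}$. We decrease $\mu$ slightly, so that the coefficients are defined up to this boundary. For holomorphic functions, integration by parts on the strip gives

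$$2|\operatorname{Re}\langle Af_x,f\rangle|\le\sup|\operatorname{Im}A|\,\|f\|_\partial^2+C\|f\|^2,\qquad |\langle(b\zeta)_x,H\rangle|\le C\|\zeta\|_\partial\|H\|_\partial .$$

Our smallness assumptions give $|\operatorname{Im}A|\le(C_0+1)s(t)$. The motion of the boundary contributes $-(C_0+2)s(t)\|f\|_\partial^2$ to $\frac d{dt}\|f\|^2$.

The functions $A_x$ and $B$ are bounded, and $\|\Phi\|_\infty\le C|H|$. We integrate the term $G_y\Phi$ by parts in $y$. Writing $\|f\|_1=\|f\|+\|f_y\|$, we find

$$\frac d{dt}\|H\|^2+c\|H_y\|^2+s\|H\|_\partial^2\le C\|H\|^2+C\|\zeta\|_\partial\|H\|_\partial,$$

$$\frac d{dt}\|\zeta\|^2+c\|\zeta_y\|^2+s\|\zeta\|_\partial^2\le C\|\zeta\|^2+\|F\|^2+\kappa(t)\big(\|H\|_1\|\zeta\|+\|H\|\,\|\zeta\|_1\big).$$

Here $\kappa=C\big(1+\sup_x|G|+\sup_x|\widehat W_{yy}|\big)$ is bounded in $L^2(0,T)$. Add a small multiple of the first inequality to the second. The boundary terms are absorbed, and Grönwall's lemma gives

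$$\sup_t\big(\|H\|^2+\|\zeta\|^2\big)+\int_0^T\big(\|H_y\|^2+\|\zeta_y\|^2\big)dt\le C\|F\|_\mu^2 .$$

The modes $e^{inx}$ are orthogonal on every strip. This estimate therefore holds for Galerkin approximations built on them, and yields a solution of (10).

On a smaller domain, $r$ and $r_x$ are then bounded in $L^\infty_tE\cap L^2_tE^1$, uniformly in $x$. By (8), $r_t-ar_{yy}$ is bounded in $L^2_tE$. The standard parabolic estimate, for each $x$, gives (9).

**Newton's method.** Write $\mathcal P(W)=W_t-aW_{yy}+N_b(W,W)$. Let $W^0=\bar W+f$, where $f_t=af_{yy}$ and $f$ corrects the initial and boundary values. Then $f$ is small on $\Omega_1$, and $e_0=\|\mathcal P(W^0)\|_1$ tends to zero.

Define $W^{j+1}=W^j+r^j$, where $r^j$ solves (8) with $\widehat W=W^j$ and $F=-\mathcal P(W^j)$. Then $\mathcal P(W^{j+1})=N_b(r^j,r^j)$. Let $\mu_j=\frac12+2^{-j-1}$ and $e_j=\|\mathcal P(W^j)\|_{\mu_j}$. By (9),

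$$e_{j+1}\le C^{j+1}e_j^2,$$

and $r^j$, $r^j_x$ have size at most $C^{j+1}e_j$ on $\Omega_{\mu_{j+1}}$ in the sense above. The sum $\sum_jC^{j+1}e_j$ tends to zero with $e_0$. Hence $W^j-\bar W$ stays small on $\Omega_{\mu_j}$, and $W^j$ converges on $\Omega_{1/2}$ to a solution close to $\bar W$. This solution is real for real $x$, by uniqueness. ∎

### 2.2 The time needed to go from one state to another

Let $\mathcal Z_\rho$ be the set of pairs $Z=(X,W)$ with $X-\mathrm{id}\in\mathcal H_\rho$, $X_x>0$ on $\mathbb R$, and $W\in\mathcal A_\rho$. Let $\mathcal Z=\bigcup_\rho\mathcal Z_\rho$. We call $\mathcal O\subset\mathcal Z$ *open* if $\mathcal O\cap\mathcal Z_\rho$ is open in $\mathcal Z_\rho$ for every $\rho$.

A control is *idle* if it is constant near its initial and final times. Idle controls can be concatenated. We define

$$\mathcal T(Z,Z')=\sup_{\mathcal O\ni Z'\ \text{open}}\ \inf\{\text{durations of idle controls steering }Z\text{ into }\mathcal O\}.$$

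An idle control $\bar X$ can be started from any diffeomorphism $X_0$ close to $\bar X(0)$, by using $\bar X+X_0-\bar X(0)$. By Proposition 3, the states steered in this way into a given open set form an open set.

**Lemma 4.**

1. *$\mathcal T(Z,Z'')\le\mathcal T(Z,Z')+\mathcal T(Z',Z'')$.*
2. *If $Z'_n\to Z'$ in some $\mathcal Z_\rho$, then $\mathcal T(Z,Z')\le\liminf\mathcal T(Z,Z'_n)$.*
3. *If a control of duration $T$, idle or not, steers $Z$ to $Z'$, then $\mathcal T(Z,Z')\le T$.*

*Proof.* For the first point, choose the control from $Z'$ first. It works on an open set containing $Z'$, and we then steer $Z$ into this set. The second point follows from the definition.

For the third, extend $X$ smoothly to negative times. On $[-\tau,0]$, use the control

$$X(0)+\omega(1+t/\tau)\,\big(X(t)-X(0)\big),$$

where $\omega=0$ near $0$ and $\omega=1$ near $1$. Proceed similarly after time $T$. The resulting control is idle. By Lemma 2 and Proposition 3, its final state tends to $Z'$ as $\tau\to0$. ∎

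## 3 Hyperbolic stage and creation of a sublayer

### 3.1 Decay of a profile without first moment

**Lemma 5.** *Let $\alpha$ stay in a compact subset of the sector $|\arg z|<\pi/4$. If $f\in E$ and $m(f)=0$, then $|e^{\alpha\partial_y^2}f|_1\le C\|y^2f\|_{L^2}$.*

*Proof.* Let $K(\cdot,z)\in E^1$ be the Dirichlet heat kernel. It is smooth in $z$ and vanishes at $z=0$. Since $m(f)=0$,

$$e^{\alpha\partial_y^2}f=\int_0^1\big(K(\cdot,z)-zK_z(\cdot,0)\big)f(z)\,dz+e^{\alpha\partial_y^2}(f1_{y>1})-K_z(\cdot,0)\int_1^\infty zf(z)\,dz .$$

The kernel in the first integral is $O(z^2)$ in $E^1$. Each of the three terms thus satisfies the bound. ∎

### 3.2 An oscillation that leaves no sublayer behind

**Proposition 6.** *Fix $\rho>0$, a bounded set $\mathcal B\subset\mathcal H_{2\rho}$, and a compact interval $I\subset(0,\infty)$ containing $1$. There exist $\delta_0,C>0$, $\gamma\in(0,\frac12]$, a complex neighbourhood $\Lambda$ of $I$, and times $T_j\to\infty$ with the following property.*

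*For $p\in\mathcal B$ and $\delta\in[-\delta_0,\delta_0]$, there is a control $Y$ on $[0,\infty)$, with $Y(0)=\mathrm{id}$, constant near $0$ and near each $T_j$, such that:*

1. *In $\mathcal H_\rho$, we have $Y(t)-\mathrm{id}=O(\delta)$ uniformly in $t$, and $Y(t)$ converges to*
$$Y(\infty)=\mathrm{id}-\delta^2Q_0\,pp'+O(\delta^3),\tag{11}$$
*where $Q_0>0$ is an absolute constant.*
2. *The solution $V$ starting from $0$ is global. The function $V^\lambda(t,x,y)=V(t,x,y/\lambda)$ extends holomorphically to $(x,\lambda)\in\Sigma_\rho\times\Lambda$, with values in $E^1$, and*
$$\big|D_{\sqrt{1+t}}V^\lambda(t,x)\big|_1\le C|\delta|(1+t)^{-\gamma}.\tag{12}$$

*Proof.* Take $\Lambda$ connected and relatively compact in $\{|\arg\lambda|<\pi/16\}$. We let $V^\lambda$ be the solution of (3) with $a$ replaced by $\lambda^2a$. For real $\lambda$, uniqueness gives $V^\lambda(y)=V^1(y/\lambda)$. By analytic continuation, $m(V^\lambda)=\lambda^2m(V^1)$ on $\Lambda$. We also let $\delta$ be complex. Every object below is holomorphic in $(x,\lambda,\delta)$.

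**Definition of the control.** Fix a nonzero real $g\in C_c^\infty(0,1)$. Fix a smooth $h$, equal to $0$ near $t=0$ and to $1$ for $t\ge\frac12$. For some $R\ge2$, set $T_0=0$ and $T_{j+1}=T_j+R^{2j+2}$.

On $[0,T_1]$, take $Y=\mathrm{id}+\delta g(t)p$. For $j\ge1$, write $Y_j=Y(T_j)$, $J_j=\partial_xY_j$ and $V_j^\lambda=D_{R^j}V^\lambda(T_j)$. Take

$$Y(T_j+R^{2j}t)=Y_j+h(t)\,q_j\quad(0\le t\le R^2),\qquad q_j=J_j^{-3}\,m(V^1_j).$$

By scaling, the $j$-th step is a problem on $[0,R^2]$ with initial datum $V_j^\lambda\in E^1_0$.

**Decay.** Let $\sigma_j=\sigma_0(j+1)^{-2}$, with $\sum\sigma_j<\rho$, and let $\rho_j=2\rho-\sum_{i<j}\sigma_i$. We prove by induction that, on $\Sigma_{\rho_j}$,

$$|V_j^\lambda|_1\le\delta_j:=C_1|\delta|\,2^{-j},\qquad |J_j-1|+|\partial_xJ_j|\le\tfrac1{20}.$$

Multiply $V_j^\lambda$ and $q_j$ by a complex number $z$. By Lemma 1, there are $c_R>0$ and an integer $N$ such that the solution exists on $[0,R^2]\times\Sigma_{\rho_{j+1}}$ when $|z|\delta_j\le c_R\sigma_j^N$. It is bounded in $E^1$. Indeed, its nonlinear term is $O(t^{-1/2})$ in $E$, and $\int_0^t(t-s)^{-1/2}s^{-1/2}ds=\pi$. The same argument treats the step $j=0$ and fixes $C_1$.

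This solution is holomorphic in $z$ and vanishes at $z=0$. By Schwarz's lemma, its value at $z=1$ is $\widetilde V+O_R(\delta_j^2\sigma_j^{-2N})$ in $E^1$, where

$$\widetilde V_t=\lambda^2J_j^2\,\widetilde V_{yy},\qquad \widetilde V|_{y=0}=-J_jh'q_j,\qquad\widetilde V(0)=V_j^\lambda .$$

We have $m(\widetilde V(1))=m(V_j^\lambda)-\lambda^2J_j^3q_j=0$. Moreover, $|\widetilde V(1)|\le C\delta_j$ with $C$ independent of $R$. Now

$$D_R\widetilde V(R^2)=\exp\big((1-R^{-2})\lambda^2J_j^2\,\partial_y^2\big)\,D_R\widetilde V(1),\qquad\|y^2D_Rf\|_{L^2}=R^{-1/2}\|y^2f\|_{L^2}.$$

Lemma 5 gives $|D_R\widetilde V(R^2)|_1\le CR^{-1/2}\delta_j$. We fix $R$ so that $CR^{-1/2}\le\frac14$. For $\delta_0$ small, we obtain

$$|V^\lambda_{j+1}|_1\le\tfrac14\delta_j+C_R\,\delta_j^2\sigma_j^{-2N}\le\delta_{j+1}.$$

The function $q_j$ and its first two derivatives are $O(\delta_j\sigma_j^{-2})$ on $\Sigma_{\rho_{j+1}}$. These bounds have sum $O(\delta)$. This closes the induction and proves that $Y$ converges. It also gives (12), with $\gamma=\log2/(2\log R)$.

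**The net displacement.** Take $\lambda=1$ and expand in powers of $\delta$. Let $F(t,y)$ solve $F_t=F_{yy}$, with $F(0,\cdot)=0$ and $F(t,0)=-g'(t)$. Then $m(F(t))=-g(t)$, which vanishes for $t\ge1$. By induction on $j$, each $q_j$ has no term of first order. Therefore

$$V=\delta\,pF+O(\delta^2),\qquad Y=\mathrm{id}+\delta\,gp+\delta^2Y^{(2)}+O(\delta^3).$$

By (12), $m(V(t))\to0$ and $m(N_b(V,V))=O((1+t)^{-1-2\gamma})$, uniformly in $\delta$. We may thus integrate (4) over $(0,\infty)$ and take the coefficient of $\delta^2$. Using (5), we find

$$0=\int_0^\infty\Big(Y^{(2)}_t+3pp'\,gg'+pp'\,Q(F)\Big)dt=Y^{(2)}(\infty)+pp'\int_0^\infty Q(F)\,dt .$$

This is (11), with $Q_0=\int_0^\infty Q(F)\,dt\in(0,\infty)$. ∎

## 4 Passive stage and dissipation of the sublayer

### 4.1 The effect of one oscillation on an arbitrary state

We now run the control of Proposition 6 very fast, on top of an arbitrary state.

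**Lemma 7.** *In the setting of Proposition 6, fix $\rho_1>0$. Fix also a set of diffeomorphisms $X_0$, with $X_0-\mathrm{id}$ bounded in $\mathcal H_{\rho_1}$ and $\partial_xX_0(\mathbb R)\subset I$. There is $\delta_1>0$ such that, for $0<\delta\le\delta_1$, $p\in\mathcal B$, $X_0$ in this set and $W_0\in\mathcal A_{\rho_1}$,*

$$\mathcal T\big((X_0,W_0),\,(Y(\infty)\circ X_0,\,W_0)\big)=0 .$$

*Proof.* Let $J_0=\partial_xX_0$. On a fixed thin strip, the function

$$\mathsf V(t,x,\cdot)=J_0(x)\,V^{J_0(x)}\big(t,X_0(x),\cdot\big)$$

is holomorphic, and both $\mathsf V$ and $\mathsf V_x$ satisfy (12). It solves (3) with control $Y\circ X_0$. Indeed, for real $x$ it is the image under (2) of the same solution of (1) as $V$.

For $j$ large, set $\tau=T_j^{-\gamma}$ and $\varepsilon=\tau/T_j$. On $[0,\tau]$, use the idle control $X(t)=Y(t/\varepsilon)\circ X_0$. The associated solution starting from $0$ is $V_\varepsilon(t)=D_{\varepsilon^{-1/2}}\mathsf V(t/\varepsilon)$. Set

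$$\ell=\sqrt{\varepsilon+t},\qquad k=\delta(1+t/\varepsilon)^{-\gamma}.$$

Then $|D_\ell V_\varepsilon|_1\le Ck$. A change of variables gives the following bounds, which also hold for $\partial_xV_\varepsilon$:

$$\|V_\varepsilon\|_\infty+\big|\min(\sqrt y,1)\,\partial_yV_\varepsilon\big|\le Ck\ell^{-2},\qquad\|\mathcal IV_\varepsilon\|_\infty\le Ck\ell^{-1},\tag{13}$$

$$|V_\varepsilon|+\big|\min(y,1)\,\partial_yV_\varepsilon\big|\le Ck\ell^{-3/2}.\tag{14}$$

We look for $W=V_\varepsilon+f$. With $Mf=N_b(V_\varepsilon,f)+N_b(f,V_\varepsilon)$, the equation is

$$f=S(t,0)W_0-\mathcal KMf-\mathcal KN_b(f,f).$$

We apply Lemma 1, on a fixed smaller strip, with the weight

$$\theta(t)=t^{-1/2}\big(k\ell^{-1}+\delta\tau^{-1/2}\big).$$

This weight satisfies the hypotheses, and $\Theta\le C\delta$ uniformly in $j$.

Since $|\mathcal If(y)|\le C\min(\sqrt y,1)\,|f|$, the bounds (13) give $|Mf|\le C\theta d^{-1/4}[\![f]\!]$. Hence $[\![\mathcal KMf]\!]\le\frac12[\![f]\!]$ if $\delta_1$ is small. This choice of $\delta_1$ does not depend on $W_0$. Since $t^{-1/2}\le\theta\sqrt\tau/\delta$, estimate (7) gives

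$$[\![\mathcal KN_b(f,g)]\!]\le C\sqrt\tau\,[\![f]\!]\,[\![g]\!].$$

So $f$ exists for large $j$, and

$$[\![f-S(t,0)W_0]\!]\le2\,[\![\mathcal KMS(t,0)W_0]\!]+O(\sqrt\tau).$$

We claim that the right-hand side tends to zero. Suppose first that $W_0$ is analytic with values in $E^1_0$. Then $S(t,0)W_0$ and its $x$-derivative are bounded in $E^1$. By (13) and (14),

$$|MS(t,0)W_0|\le Ck\ell^{-3/2}\le C\tau^{1/4}\theta,$$

and the claim follows. For general $W_0$, approximate it by $e^{s\partial_y^2}W_0$ and use the uniform bound on $\mathcal KM$.

Finally, (14) gives $|V_\varepsilon(\tau)|\le CT_j^{-\gamma}\tau^{-3/4}=C\tau^{1/4}$. Thus $(X(\tau),W(\tau))$ tends to $(Y(\infty)\circ X_0,W_0)$ on a fixed strip, while $\tau\to0$. Lemma 4 concludes the proof. ∎

### 4.2 Arbitrary deformations in arbitrarily short time

**Proposition 8.** *For any states $(X,W)$ and $(X',W)$, we have $\mathcal T((X,W),(X',W))=0$.*

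*Proof.* Consider first a smooth path $(X^s)_{0\le s\le1}$ of analytic diffeomorphisms whose velocity $\xi^s=\partial_sX^s\circ(X^s)^{-1}$ has zero mean. Equivalently,

$$\int_{\mathbb T}\partial_sX^s\,\partial_xX^s\,dx=0 .\tag{15}$$

For a large constant $C$, the functions

$$p_s=\Big(C-\frac2{Q_0}\int_0^x\xi^s\Big)^{1/2}$$

are periodic, analytic and bounded on a common strip. They satisfy $-Q_0\,p_sp_s'=\xi^s$.

Take an interval $I$ containing $1$, and containing the range of all $\partial_xX^s$ in its interior. Let $\delta=n^{-1/2}$. Starting from $X_0=X^0$, define $X_{i+1}=Y(\infty)\circ X_i$, where $Y$ is built from $p_{i/n}$. By (11),

$$X_{i+1}=X_i+n^{-1}\xi^{i/n}(X_i)+O(n^{-3/2}).$$

This is Euler's scheme for the flow of $\xi^s$. The discrete Grönwall lemma gives $X_i=X^{i/n}+O(n^{-1/2})$ on a fixed thin strip. For large $n$, Lemma 7 therefore applies to every step. Lemma 4 yields $\mathcal T((X^0,W),(X^1,W))=0$.

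The path $(1-s)X+sX'+c(s)$ satisfies (15) for a suitable real function $c$ with $c(0)=0$. Hence we can go from $X$ to $X'+c(1)$.

It remains to realize translations. For $0<e<1$, the path

$$\Gamma^s(x)=x+e\cos(x-s)+\tfrac12e^2s,\qquad0\le s\le2\pi,$$

satisfies (15), and $\Gamma^{2\pi}=\Gamma^0+\pi e^2$. Condition (15) is preserved by composition on the right with a fixed diffeomorphism, and by reversal of $s$. We can therefore add $\pm\pi e^2$ to any diffeomorphism. By repetition, we can add any real constant. ∎

It follows that $\mathcal T((X,W),(X',W'))$ does not depend on $X$ and $X'$. We write it $\mathcal T(W,W')$.

## 5 Parabolic stage and global approximate controllability

### 5.1 Averaging the viscosity

**Proposition 9.** *Let $\varphi$ be an analytic diffeomorphism. Let $\bar a$ and $\bar b$ be the mean values over $\mathbb T$ of $(\varphi')^2$ and $(\varphi')^{-2}$. Let $\beta\in C^\infty([0,T];\mathcal H_\rho)$, and let $\bar W$ be a solution on $[0,T]$ of*

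$$\bar W_t-\bar a\bar W_{yy}+N_{\bar b}(\bar W,\bar W)=0,\qquad\bar W|_{y=0}=\beta .\tag{16}$$

*Then $\mathcal T(\bar W(0),\bar W(T))\le T$.*

*Proof.* By the triangle inequality, it suffices to treat subintervals of length $T'\le T_*$, for some $T_*>0$ independent of the subinterval. We write the proof on $[0,T']$.

Let $t_i=iT'/n$. On $[t_i,t_{i+1}]$, let $X$ solve

$$X_t=-\beta/X_x,\qquad X(t_i,x)=\varphi(x+i).$$

For large $n$, the abstract Cauchy–Kovalevskaya theorem [19] provides such a solution, smooth in $t$ and bounded on a fixed strip. On a smaller strip, $X=\varphi(\cdot+i)+O(1/n)$, together with its $x$-derivatives.

Let $a_n$ and $b_n$ be the resulting coefficients, which are piecewise continuous in time. The boundary value $-JX_t$ is exactly $\beta$. The integers are equidistributed modulo $2\pi$. Hence, uniformly in $t$ and on a fixed strip,

$$\int_0^t(a_n-\bar a)\to0,\qquad\int_0^t(b_n-\bar b)\to0,\qquad\int_0^t\partial_xb_n\to0 .\tag{17}$$

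Let $\mathcal F_n(W)$ be the right-hand side of (6), with coefficients $a_n,b_n$ and initial datum $\bar W(0)$. We use the weight $\theta=t^{-1/2}$ on a strip smaller than that of (17). By Lemma 1, the maps $\mathcal F_n$ are $\frac12$-contractions of a common ball containing $\bar W$, provided that $T'\le T_*$. The time $T_*$ depends only on $\varphi$, $\beta$ and the bounds for $\bar W$ on $[0,T]$. The fixed points $W^n$ satisfy

$$[\![W^n-\bar W]\!]\le2\,[\![\mathcal F_n(\bar W)-\bar W]\!].$$

We show that the right-hand side tends to zero. By Cauchy's estimate, it suffices to prove convergence for $|\cdot|+\sqrt t\,|\partial_y\cdot|$ on the larger strip. Apart from $\beta\chi$, the expression $\mathcal F_n(\bar W)$ consists of $S_n(t,0)f$, with $f$ fixed, and of terms

$$\int_0^t\mu_n(s)\,S_n(t,s)\,G(s)\,ds,\qquad\mu_n\in\{1,\ a_n,\ b_n,\ \partial_xb_n\}.$$

Here $G$ does not depend on $n$, is continuous for $s>0$, and is $O(s^{-1/2})$ in $E$.

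As $t\to0$, these integrals and $S_n(t,0)f-f$ tend to zero in our norm, uniformly in $n$. For $t$ bounded below, the times $s$ close to $0$ or to $t$ give uniformly small contributions. For $t-s$ bounded below, (17) shows that $S_n(t,s)\to e^{\bar a(t-s)\partial_y^2}$ uniformly as operators from $E$ to $E^1$. The remaining integrals then converge by (17), because $e^{\bar a(t-s)\partial_y^2}G(s)$ is continuous in $s$ with values in $E^1$. The limit is the right-hand side of (6) for system (16), which equals $\bar W$.

On each $[t_i,t_{i+1}]$, the function $W^n$ solves (3) with a smooth control. By Proposition 8, the jumps of $X$ at the times $t_i$ take no time. Lemma 4 gives $\mathcal T(\bar W(0),W^n(T'))\le T'$. We conclude by letting $n\to\infty$. ∎

### 5.2 Reduction to the heat equation

**Proposition 10.** *For all analytic $W_0$ and $W_1$, we have $\mathcal T(W_0,W_1)=0$.*

*Proof.* For $0<r<1$, let $\varphi'=\frac12(1+P_r)$, where $P_r(x)=\sum_nr^{|n|}e^{inx}>0$ is the Poisson kernel. The mean of $\varphi'$ is $1$, so $\varphi$ is an analytic diffeomorphism. We have $\bar b\le4$, and $\bar a\to\infty$ as $r\to1$.

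Fix $\beta\in C^\infty([0,1];\mathcal H_\rho)$, and consider (16) with boundary value $\beta(\bar at,x)$. In the time $s=\bar at$, it becomes

$$W_s-W_{yy}+N_{\bar b/\bar a}(W,W)=0,\qquad W|_{y=0}=\beta,\qquad W(0)=W_0 .$$

Since $\bar b/\bar a\to0$, Lemma 1 shows that the solution exists on $[0,1]$ for $r$ close to $1$. It converges on a fixed strip to the solution $H$ of $H_s=H_{yy}$ with the same data. The original duration is $1/\bar a$. Proposition 9 and Lemma 4 give

$$\mathcal T(W_0,H(1))=0 .$$

It remains to check the classical approximate controllability of the heat equation. Starting from zero, a boundary value $\beta\in C_c^\infty(0,1)$ produces at time $1$ the function

$$\frac{y}{\sqrt{4\pi}}\int_0^1\beta(1-s)\,s^{-3/2}e^{-y^2/4s}\,ds .$$

If $f\in E$ is orthogonal to all these functions, then $\int_0^\infty y\,e^{-y^2/4s}f(y)(1+y)^4dy=0$ for $0<s<1$. The injectivity of the Laplace transform gives $f=0$. These functions are therefore dense in $E$.

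On a smaller strip, $W_1-e^{\partial_y^2}W_0$ is a uniform limit of trigonometric polynomials in $x$ with coefficients in $E$. Approximating each coefficient, we obtain boundary values for which $H(1)\to W_1$ on that strip. Lemma 4 concludes the proof. ∎

### 5.3 Proof of Theorem 1

We choose the controls backwards in time.

**The last interval.** Let $\omega$ be smooth on $[0,1]$ and zero near $0$, with $\omega(1)=0$ and $\omega'(1)=1$. Let $\psi$ be smooth, equal to $1$ near $0$ and to $0$ near $1$. From a state $(X_0,W)$, apply on $[0,\tau]$ the control

$$X=\mathrm{id}+\tau\,\omega(t/\tau)\,U_1+\psi(t/\tau)\,(X_0-\mathrm{id}).$$

At the final time, $X=\mathrm{id}$ and $U=U_1$, so that $W=u-U_1$.

By Lemma 2, we can fix $\tau<T/4$ such that the state $(\mathrm{id},w_1)$ ends at a distance less than $\eta$ from $w_1$, in the norm of Theorem 1. By Proposition 3, the same holds for every state in an open set $\mathcal O_3\ni(\mathrm{id},w_1)$.

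**From rest to the target.** By Proposition 10, an idle control of duration less than $T/4$ steers $(\mathrm{id},0)$ into $\mathcal O_3$. It does the same for an open set $\mathcal O_2\ni(\mathrm{id},0)$.

**Waiting.** Let $\mathcal O_1$ be the set of states whose solution with constant control exists on $[0,T]$ and stays in $\mathcal O_2$. This set contains $(\mathrm{id},0)$. It is open by Proposition 3 and the compactness of each orbit.

**From the initial state to rest.** Start with the control $X=\mathrm{id}-\tau'\,\omega(1-t/\tau')\,U_0$ on $[0,\tau']$. It satisfies $U(0)=U_0$, and equals $\mathrm{id}$ near $t=\tau'$. By Lemma 2, the solution starting from $w_0$ exists on this interval for some $\tau'<T/4$. By Proposition 10, an idle control of duration less than $T/4$ then steers its final state into $\mathcal O_1$.

We concatenate these controls, and choose the waiting time so that the total duration is $T$. Formula (2) gives the required solution of (1). ∎

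## 6 Two obstructions

*Proof of Theorem 2.* We take $X(0)=\mathrm{id}$.

**Exact controllability.** We use the backward uniqueness theorem of Escauriaza, Seregin and Šverák [7], in the following form. Let $f$ be smooth and bounded on $[t_0,T]\times[0,\infty)$. If $|f_t-f_{yy}|\le C(|f|+|f_y|)$ and $f(T,\cdot)=0$, then $f=0$. No boundary condition is needed.

Fix a real $x$ and $t_0>0$. On $[t_0,T]$, the functions $W$, $W_x$ and $(b\,\mathcal IW)_x$ are bounded. Thus (3) gives

$$|W_t-aW_{yy}|\le C(|W|+|W_y|)$$

pointwise. A change of time reduces $a$ to $1$. If $W(T)=0$, we deduce that $W=0$ on $[t_0,T]$. Letting $t_0\to0$ gives $w(0)=0$.

**Symmetric flows.** If $U$ and $w(0)$ are odd, then $X$ is odd, and so is $W$ by uniqueness. Set

$$F=W_x(t,0,\cdot)=J^2\,w_x(t,0,\cdot/J),$$

where $J$ and $b$ are now evaluated at $x=0$. At this point, $\partial_xN_b(W,W)=b\,(F^2-F_y\,\mathcal IF)$. Differentiating (4) in $x$ and using (5), we obtain

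$$\frac d{dt}\Big[J^4\Big(\int_0^\infty y\,w_x(t,0,y)\,dy+\frac14\Big)\Big]=-b\,Q(F)\le0 .$$

If the quantity in brackets is negative at $t=0$, it remains negative. ∎

## 7 Conclusion

Two facts explain why the pressure can control a boundary layer. First, the first moment of a sublayer obeys a law with a positive quadratic term. At a point of symmetry, this sign is an obstruction. Elsewhere, it lets an oscillation displace the fluid while its sublayer disappears. Second, such a displacement changes the thickness of the layer, and the square of the stretching factor can have an arbitrarily large mean.

The result is qualitative. The controls are very large, and we do not estimate their cost. We have treated only two space dimensions and tangentially analytic data. We also do not claim that the controlled layers describe Navier–Stokes flows at small viscosity, where instabilities absent from (1) may appear. These questions remain open.
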